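# An exponential improvement of the Bannai–Bannai–Stanton bound for few-distance sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A subset of $\mathbb R^d$ with at most $s$ distances has at most $\binom{d+s}{s}$ points. We improve this bound by a factor exponential in $d$ whenever $s/d$ is bounded away from zero. We also show that, as $d\to\infty$, the classical bound has the correct order of magnitude exactly when $s=O(\sqrt d)$. The proofs replace the scalar kernel of Petrov and Pohoata by matrix-valued kernels.

## 1. Introduction

Let $g(d,s)$ be the largest size of a subset of $\mathbb R^d$ that determines at most $s$ nonzero distances. Let $\mathcal P_m$ be the space of real polynomials of degree at most $m$ on $\mathbb R^d$, and put
$$N(m)=\dim\mathcal P_m=\binom{d+m}{m}.$$

### Previous results

Bannai, Bannai and Stanton [1], and independently Blokhuis [3], proved in 1983 that
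$$g(d,s)\le\binom{d+s}{s}.\tag{1}$$
Petrov and Pohoata [15] gave a short proof based on the Croot–Lev–Pach lemma [6]. Equality holds for $s=1$, for $d=1$, and for $(d,s)=(8,2)$ [12]. The $0/1$ vectors of length $d+1$ with $s$ ones show that $g(d,s)\ge\binom{d+1}{s}$.

Better upper bounds are known in three settings.

- **Under extra hypotheses:** for sets on a sphere [7, 9], on an algebraic variety [11], or with a prescribed distance ratio [5].
- **For very small parameters:** see [12, 17].
- **For fixed $d$ and $s\to\infty$:** this is the Erdős distinct distances problem. Following [16, 10, 18], the preprint [13] gives $g(d,s)\le C_d\,s^{d/2}$ for each fixed $d\ge3$. The constants depend on $d$, so these statements give no bound when $d$ and $s$ grow together.

To my knowledge, (1) has remained the best bound for arbitrary sets in high dimension, for example when $s$ is proportional to $d$. It is still quoted as the general bound in the recent paper [8].

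### New results

**Theorem 1.** For all integers $d\ge1$ and $0\le r<s$,
$$g(d,s)\le N(s-r)+\frac{N(s+r+1)-N(s-r+1)}{d}.$$

The case $r=0$ is (1). For $s\ge2$, the case $r=1$ reads
$$g(d,s)\le\left(\frac{s}{d+s}+\frac{d+2s+3}{(s+1)(s+2)}\right)\binom{d+s}{s}.\tag{2}$$
This is strictly better than (1) whenever $(d-2)s^2>d^2+d+3s$, that is, from about $s=\sqrt d$ onwards. For example, it gives $g(8,4)\le478$ in place of $495$, and $g(10,10)\le138567$ in place of $184756$.

The main result is an exponential saving.

**Theorem 2.** There is an absolute constant $\varepsilon>0$ such that, for all $d,s\ge1$,
$$g(d,s)\le 8^{-\lfloor\varepsilon d\min(1,\,s/d)^{30}\rfloor}\binom{d+s}{s}.$$
In particular, for every $\sigma>0$ there is $\delta>0$ such that
$$g(d,s)\le e^{-\delta d}\binom{d+s}{s}$$
for all sufficiently large $d$ and all $s\ge\sigma d$.

The proof gives $\varepsilon=10^{-29}$. Neither this constant nor the exponent $30$ has been optimized.

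**Corollary 3.** Let $d\to\infty$ and $s=s(d)\ge1$. Then
$$g(d,s)=o\!\left(\binom{d+s}{s}\right)\quad\text{if and only if}\quad \frac{s}{\sqrt d}\to\infty .$$

Thus we improve the order of magnitude of (1) throughout the high-dimensional range in which this is possible. We do not improve (1) for fixed $s$ and $d\to\infty$, where it is asymptotically sharp. For fixed $d$ and $s\to\infty$, the distinct distances results above are stronger than ours.

### Method and credit

We use the degree-splitting observation of [6, 15]:

> **(∗)** Each monomial of a polynomial in $(x,y)$ of total degree at most $2m$ has degree at most $m$ in $x$ or degree at most $m$ in $y$.

We apply it to vector-valued functions on the point set. Passing from scalar matrices to block matrices is the idea behind the fractional Haemers bound [4]. Attaching a space of harmonic polynomials to each point was suggested by the "moving subspace" bounds for codes in [14, Chapter 2]; see also [2]. No result of these papers is needed below. The main new ingredient is a weighted interpolation theorem, Proposition 5, which holds for every sufficiently large finite set of real nodes.

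Throughout, $A\subset\mathbb R^d$ is a finite set with at most $s$ distances, and
$$b=b(x,y)=-\tfrac12|x-y|^2 .$$
Fix a set $S$ of exactly $s$ negative numbers that contains $b(a,a')$ for all distinct $a,a'\in A$.

## 2. Proof of Theorem 1

Let $F(t)=\prod_{\beta\in S}(t-\beta)$. Let $p$ be the monic orthogonal polynomial of degree $r$ for the counting measure on $S$, so that
$$\sum_{\beta\in S}p(\beta)\beta^i=0\qquad(0\le i<r).$$
The zeros of $p$ lie in the convex hull of $S$. Hence $p(0)F(0)\ne0$.

For some polynomial $q$ we have
$$\frac{pF'}{F}=q+\sum_{\beta\in S}\frac{p(\beta)}{t-\beta}.$$
By orthogonality, the last sum is $O(t^{-r-1})$ at infinity. Therefore $pF'=qF+R$ for a polynomial $R$ of degree at most $s-r-1$.

Choose $G$ with $G'=pF$. Then $\deg G=s+r+1$ and $G''=(p'+q)F+R$. Define a $d\times d$ matrix kernel by
$$K_{ij}(x,y)=\partial_{x_i}\partial_{y_j}G(b)+R(b)(x_i-y_i)(x_j-y_j).\tag{3}$$
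Since $\partial_{x_i}\partial_{y_j}G(b)=G'(b)\delta_{ij}-G''(b)(x_i-y_i)(x_j-y_j)$, we get
$$K_{ij}(x,y)=F(b)\Big(p(b)\delta_{ij}-(p'+q)(b)\,(x_i-y_i)(x_j-y_j)\Big).$$
Thus every $f:A\to\mathbb R^d$ satisfies
$$\sum_{a,a'\in A}f(a)^{\mathsf T}K(a,a')f(a')=p(0)F(0)\sum_{a\in A}|f(a)|^2.\tag{4}$$

Consider the space of polynomial vector fields
$$\mathcal V=(\mathcal P_{s-r})^d+\nabla\mathcal P_{s+r+1}.$$
Suppose that $\sum_a\langle f(a),v(a)\rangle=0$ for all $v\in\mathcal V$. The polynomial $G(b)$ has total degree $2(s+r+1)$, and the second term of (3) has total degree at most $2(s-r)$. By (∗), both terms of (3) contribute zero to the left side of (4). Hence $f=0$.

It follows that $d|A|\le\dim\mathcal V$. Since $\nabla\mathcal P_{s-r+1}\subset(\mathcal P_{s-r})^d$,
$$\dim\mathcal V\le dN(s-r)+N(s+r+1)-N(s-r+1).\qquad\blacksquare$$

## 3. From interpolation to a bound on $|A|$

Assume $d\ge3$. Let $\mathcal H_j$ be the degree $j$ part of $\mathbb R[\xi_1,\dots,\xi_d]/(|\xi|^2)$. Its dimension is that of the harmonic polynomials of degree $j$:
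$$h_j=\frac{2j+d-2}{d-2}\binom{j+d-3}{j}.\tag{5}$$

Fix an integer $c\ge1$. Give the monomial $t^iz^j$ the *weight* $i+cj$. The weight $\operatorname{wt}P$ of a polynomial $P(t,z)$ is the largest weight of its monomials.

**Proposition 4.** Let $k\ge0$ and $L\ge ck$ be integers. Suppose that $P\in\mathbb R[t,z]$ has weight at most $L$ and satisfies
$$P(z,z)\equiv1,\qquad P(\beta+z,z)\equiv0\quad(\beta\in S)\pmod{z^{k+1}}.\tag{6}$$
Then
$$|A|\le\sum_{j=0}^k\frac{h_j}{h_k}\,N(L+k-cj).$$

*Proof.* We work in $\mathbb R[x,y,\xi,\eta]/(|\xi|^2,|\eta|^2)$, where each of $x,y,\xi,\eta$ has $d$ coordinates. Put
$$u=\langle\xi,\eta\rangle,\qquad v=-\langle\xi,x-y\rangle\langle\eta,x-y\rangle .$$
For a polynomial $G$ in one variable and $0\le l\le k$, define
$$K_{G,l}=u^l\,(\xi\cdot\nabla_x)^{k-l}(\eta\cdot\nabla_y)^{k-l}G(b).$$
In our ring,
$$b(x+\lambda\xi,y+\mu\eta)=b-\lambda\langle\xi,x-y\rangle+\mu\langle\eta,x-y\rangle+\lambda\mu u .$$
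Taking the coefficient of $(\lambda\mu)^{k-l}$ in the Taylor expansion of $G$ gives
$$K_{G,l}=(k-l)!^2\sum_{i=0}^{k-l}\frac{G^{(k-l+i)}(b)}{i!^2\,(k-l-i)!}\,v^iu^{k-i}.\tag{7}$$

Write $P(t+z,z)\equiv\sum_{i=0}^kP_i(t)z^i\pmod{z^{k+1}}$, and define
$$\Theta(P)=\sum_{i=0}^k\binom ki P_i(b)\,v^iu^{k-i}.$$
We claim that
$$\Theta(P)=\sum_{l=0}^kK_{G_l,l}\quad\text{for some polynomials }G_l\text{ with }\deg G_l\le L+k-cl.\tag{8}$$

By linearity, it suffices to prove (8) for a monomial $t^nz^j$ with $n+cj\le L$ and $j\le k$. Choose a polynomial $\gamma$ of degree $n+j$ with $\gamma^{(j)}=t^n$. For this monomial,
$$P_i=\frac{(i)_j}{i!}\,\gamma^{(i)},\qquad\text{where }(i)_j=i(i-1)\cdots(i-j+1).$$
As a polynomial in $i$, the factor $(i)_j$ is a linear combination of the polynomials $(k-i)_l$ with $l\le j$. If $G^{(k-l)}=\gamma$, then (7) gives
$$\sum_{i=0}^k\binom ki\frac{(k-i)_l}{i!}\,\gamma^{(i)}(b)\,v^iu^{k-i}=\frac{k!}{(k-l)!^2}\,K_{G,l}.$$
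Here $\deg G=n+j+k-l\le L-(c-1)j+k-l\le L+k-cl$. This proves (8).

Now let $(f_a)_{a\in A}$ be linear functionals on $\mathcal H_k$ such that
$$\sum_{a\in A}f_a\Big(w(\xi)\,\big((\xi\cdot\nabla)^{k-l}\varphi\big)(a)\Big)=0\tag{9}$$
for all $0\le l\le k$, $w\in\mathcal H_l$ and $\varphi\in\mathcal P_{L+k-cl}$. Consider
$$\Sigma=\sum_{a,a'\in A}(f_a\otimes f_{a'})\big(\Theta(P)|_{x=a,\,y=a'}\big),$$
where $f_a$ acts on $\xi$ and $f_{a'}$ acts on $\eta$. Applying (∗) to each $G_l(b)$ in (8), and then using (9), we obtain $\Sigma=0$.

On the other hand, (6) says that $\Theta(P)|_{x=a,\,y=a'}$ equals $u^k$ if $a=a'$ and $0$ otherwise. Hence
$$\Sigma=\sum_{a\in A}\sum_{|\alpha|=k}\frac{k!}{\alpha!}\,f_a(\xi^\alpha)^2,$$
and every $f_a$ is zero.

So the linear system (9), which has $|A|h_k$ unknowns and at most $\sum_lh_lN(L+k-cl)$ independent equations, has only the zero solution. $\blacksquare$

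The obvious solution of (6) is $\prod_{\beta\in S}\big(1-(t-z)/\beta\big)$, truncated modulo $z^{k+1}$. For $k\le s$ it has weight $s+ck-k$, and then the term $j=k$ in Proposition 4 is exactly $N(s)$. We need a solution of smaller weight.

## 4. Weighted interpolation at real nodes

In this section $c\ge30$ and $r\ge1$ are integers, and
$$E=cr,\qquad k=26r .$$
Let $B\subset\mathbb R$ be a set of size $n>8E$, and now put $F(t)=\prod_{\beta\in B}(t-\beta)$.

**Proposition 5.** The map
$$P\longmapsto\big(P(\beta+z,z)\bmod z^{k+1}\big)_{\beta\in B}$$
sends the real polynomials of weight at most $n-2+ck-E$ onto $\big(\mathbb R[z]/(z^{k+1})\big)^B$.

### 4.1. The dual statement

Let $\mathbb K=\mathbb C((t^{-1}))$. The degree of a series in $\mathbb K$ is its largest exponent of $t$, with $\deg0=-\infty$. Put $\mathcal R_m=\mathbb K[z]/(z^m)$. For $\Psi=\sum_{j<m}\psi_jz^j\in\mathcal R_m$, set
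$$\operatorname{wt}\Psi=\max_j\,(\deg\psi_j+cj).$$
Define the complex vector spaces
$$H_m(\ell)=\big\{\Psi\in\mathcal R_m:\ \operatorname{wt}\Psi\le\ell-n,\ \ F(t-z)\Psi\in\mathbb C[t,z]/(z^m)\big\}.$$

**Lemma 6.** $H_{k+1}(E)=0$.

*Proof of Proposition 5, assuming Lemma 6.* Without the weight restriction the map is onto, by Lagrange interpolation in the variable $t-z$. It kills the ideal $(F(t-z),z^{k+1})$. So if the proposition fails, there is a nonzero linear functional $W$ on $\mathbb R[t,z]$ that kills this ideal and all polynomials of weight at most $L=n-2+ck-E$. Put
$$\phi_j=\sum_{i\ge0}W(t^iz^{k-j})\,t^{-i-1},\qquad\Phi=\sum_{j=0}^k\phi_jz^j\ne0 .$$
Then $W(P)$ is the coefficient of $t^{-1}z^k$ in $P\Phi$. Since $W$ kills all multiples of $F(t-z)$, the element $F(t-z)\Phi$ of $\mathcal R_{k+1}$ has no negative powers of $t$. Moreover,
$$\deg\phi_j\le-\big(L-c(k-j)\big)-2=E-n-cj .$$
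Thus $\Phi\in H_{k+1}(E)$, contradicting Lemma 6. $\blacksquare$

### 4.2. Proof of Lemma 6

We show that a nonzero element of $H_{k+1}(E)$ satisfies a first-order differential equation of low degree. Solving that equation yields a rational approximation to $F'/F$ that is impossibly good for a polynomial with distinct real roots.

Let $\partial=\partial_t+\partial_z$. This derivation maps $\mathcal R_m$ to $\mathcal R_{m-1}$, lowers weight by at least $1$, and kills functions of $t-z$. We use two elementary facts.

**(H1)** Multiplication by a polynomial of weight at most $\ell'$ maps $H_m(\ell)$ into $H_m(\ell+\ell')$. Both truncation and $\partial$ map $H_m(\ell)$ into $H_{m-1}(\ell)$.

**(H2)** If $\psi_j$ is the first nonzero coefficient of $\Psi\in H_m(\ell)$, then $F\psi_j$ is a nonzero polynomial of degree at most $\ell-cj$. In particular, $j\le\ell/c$.

Filtering by powers of $z$ and using (H2), we get
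$$\dim H_m(ci)\le\pi(i):=\sum_{j=0}^i(cj+1)=\frac{(i+1)(ci+2)}2 .$$
The number $\pi(i)$ is also the dimension of the space of polynomials of weight at most $ci$.

Suppose that $0\ne\Phi\in H_{26r+1}(E)$. By (H2), we may divide by a power $z^j$ with $j\le r$ and truncate. So we may assume that
$$\Phi=\sum_j\phi_jz^j\in H_{25r+1}(E),\qquad\phi_0\ne0 .$$
Then $\Phi$ is a unit, and
$$Q:=F\phi_0\ \text{ is a nonzero polynomial with }\deg Q\le E,\qquad\deg\phi_0\ge-n.\tag{10}$$
Put $I=3r+1$ and $m=22r$. After truncation, $\partial^i\Phi\in H_m(E)$ for $0\le i\le I$.

#### Step 1. The ratios $\partial^i\Phi/\Phi$ are rational functions of low degree.

Call a rational function *small* if it can be written as $U/V$ with $U,V\in\mathbb C[t,z]$ of weight at most $3E$ and $V(t,0)\ne0$. Such $U$ and $V$ have $z$-degree at most $3r$, and $U/V$ has an expansion in $\mathbb K[[z]]$.

We claim that for each $\Psi\in H_m(E)$ there is a small function $\omega_\Psi$ with $\Psi=\omega_\Psi\Phi$ in $\mathcal R_m$.

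The linear map $(U,V)\mapsto V\Psi-U\Phi$ sends pairs of polynomials of weight at most $3E$ into $H_m(4E)$. Since
$$\pi(4r)\le\tfrac{16}9\,\pi(3r)<2\pi(3r),$$
its kernel contains a pair $(U,V)\ne(0,0)$. We have $V\ne0$, because $\Phi$ is a unit and $\deg_zU<m$.

If $z\mid V$, then also $z\mid U$. In that case $(V/z)\Psi-(U/z)\Phi$ lies in $H_m(4E)$ and is divisible by $z^{m-1}$. It is zero by (H2), since $m-1>4r$. Repeating this division, we reach $V(t,0)\ne0$. This proves the claim.

Let $\omega_0=1$, let $\omega_i=\omega_{\partial^i\Phi}$ for $1\le i\le I$, and let $\omega=\omega_1$. The identities
$$\omega_{i+1}=\partial\omega_i+\omega\,\omega_i\qquad(0\le i<I)\tag{11}$$
and $\omega_{\Psi+\lambda\Psi'}=\omega_\Psi+\lambda\omega_{\Psi'}$ (for $\lambda\in\mathbb C$) hold modulo $z^{m-1}$. After clearing denominators, they are congruences between polynomials of $z$-degree at most $12r<m-1$. They therefore hold exactly in $\mathbb C(t,z)$. In particular, every linear combination of $\omega_0,\dots,\omega_I$ is small.

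#### Step 2. The form of $\omega$.

We show that
$$\omega=\frac{\partial R}{R}+\chi(t),\tag{12}$$
where

- $R\in\mathbb C[t,z]$ has weight at most $3E$, and $R_0:=R(t,0)\ne0$;
- $\chi\in\mathbb C(t)$ has a denominator of degree at most $3E$, and $\deg\chi\le-1$.

*Poles that involve $z$.* Let $p\in\mathbb C[t,z]$ be irreducible with $\deg_zp\ge1$, and suppose that $\omega$ has a pole of order $\nu\ge1$ along $p$. A small function has pole order at most $3r<I$ along $p$.

If $\nu\ge2$ or $\partial p=0$, induction using (11) shows that $\omega_i$ has pole order exactly $i\nu$. This is impossible for $i=I$. Thus $\nu=1$ and $\partial p\ne0$. Also $p\nmid\partial p$, because $\partial p$ has smaller total degree than $p$.

Write $\omega=\alpha\,\partial p/p$, where $\alpha$ is a unit in the local ring at $p$. Induction using (11) gives $\omega_i=\gamma_i(\partial p/p)^i$, with $\gamma_i$ in that local ring and
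$$\gamma_i\equiv\alpha(\alpha-1)\cdots(\alpha-i+1)\pmod p .$$
Since $\omega_I$ has pole order less than $I$, we have $\gamma_I\equiv0$. Hence $\alpha\equiv a_p\pmod p$ for an integer $a_p$ with $1\le a_p\le3r$. It follows that $\omega-a_p\,\partial p/p$ is regular along $p$, and that $\omega_{a_p}$ has pole order exactly $a_p$.

Let $R=\prod p^{a_p}$, the product being over these finitely many poles. A generic linear combination of the $\omega_i$ has pole order at least $a_p$ along every such $p$, so $R$ divides its denominator. That combination is small. Hence $\operatorname{wt}R\le3E$ and $R_0\ne0$.

*The remainder does not involve $z$.* By construction, $\chi=\omega-\partial R/R$ lies in $\mathbb C(t)[z]$. For a rational function, let $\deg_z$ be the $z$-degree of the numerator minus that of the denominator. The operator $\partial$ does not increase $\deg_z$.

If $\deg_z\omega>0$, then (11) gives $\deg_z\omega_I\ge I$, which is impossible for a small function. Hence $\deg_z\chi\le0$, and so $\chi\in\mathbb C(t)$. Write $\omega=U/V$ as in Step 1. The reduced denominator of $\chi$ divides $VR$ and is coprime to $R$. It therefore divides $V$ and has degree at most $3E$.

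*The degree of $\chi$.* Let $\operatorname{tdeg}$ denote total degree in $(t,z)$, so that $\operatorname{tdeg}\Phi=\max_j(\deg\phi_j+j)$. If $j$ attains this maximum, then
$$\deg\phi_j+j\ge\deg\phi_0\ge-n,\qquad\deg\phi_j+cj\le E-n .$$
Hence $(c-1)j\le E$, and so $j\le2r$.

If $U\ne0$, the product of the top homogeneous parts of $U$ and $\Phi$ has $z$-degree at most $5r<m$, so it is nonzero in $\mathcal R_m$. The equation $U\Phi=V\partial\Phi$ then gives
$$\operatorname{tdeg}U+\operatorname{tdeg}\Phi\le\operatorname{tdeg}V+\operatorname{tdeg}\Phi-1 .$$
Thus $\omega$ has total degree at most $-1$. So does $\partial R/R$, and therefore $\deg\chi\le-1$. This completes Step 2.

#### Step 3. Separation of variables.

We use formal series $t^\alpha(y_0+y_1t^{-1}+\cdots)$ with $\alpha\in\mathbb C$ and $y_0\ne0$, and call $\alpha$ the leading exponent. For such a series $Y$, the symbol $Y(t-z)$ means $\sum_jY^{(j)}(t)(-z)^j/j!$.

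Since $\deg\chi\le-1$, there is such a series $\Gamma$ with $\Gamma'=\chi\Gamma$. Put $\Lambda=\phi_0/(R_0\Gamma)$. Then
$$\Phi=R(t,z)\,\Gamma(t)\,\Lambda(t-z)\quad\text{in }\mathcal R_m.\tag{13}$$
Indeed, the nonintegral powers of $t$ cancel on the right, and the two sides agree at $z=0$. By (12), both sides satisfy $\partial X=\omega X$ modulo $z^{m-1}$, and this equation determines each coefficient of $X$ from the preceding ones.

Expand $R$ in powers of $t-z$, with coefficients in $\mathbb C[t]$. Choose a basis $g_0,\dots,g_\rho$ of the span of these coefficients whose members have pairwise distinct degrees. This gives
$$R=\sum_{a=0}^{\rho}g_a(t)\,q_a(t-z),\qquad\rho\le3r,$$
with nonzero polynomials $q_a$ of degree at most $3r$. Setting $z=0$ shows that we may number the terms so that $\deg(g_0q_0)\ge\deg R_0$. With $w_a=\Gamma g_a$ and $Y_a=q_a\Lambda$, equation (13) becomes
$$\Phi=\sum_{a=0}^\rho w_a(t)\,Y_a(t-z).$$

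If $\rho\ge1$, apply the operator $t(\partial-w_\rho'/w_\rho)$. It maps $\mathcal R_m$ to $\mathcal R_{m-1}$, does not increase weight, and kills the last summand. For $a<\rho$, it multiplies $w_a$ by
$$t\left(\frac{w_a'}{w_a}-\frac{w_\rho'}{w_\rho}\right)=\deg g_a-\deg g_\rho+O(t^{-1}).$$
The constant term here is nonzero, so the leading exponents of the remaining $w_a$ do not change. We can therefore repeat the operation.

After $\rho$ steps we obtain an element
$$w(t)\,Y(t-z)\in\mathcal R_{19r},\qquad Y=q_0\Lambda,$$
of weight at most $E-n$. Its coefficient of $z^0$ satisfies
$$\deg(wY)=\deg(g_0q_0\phi_0/R_0)\ge-n .$$
Dividing the coefficient of $z^j$ by that of $z^0$, we conclude that
$$\deg\big(Y^{(j)}/Y\big)\le E-cj\qquad(0\le j<19r).\tag{14}$$

#### Step 4. The contradiction.

Let $\alpha$ be the leading exponent of $Y$. For $j=2r$, the right side of (14) is $-cr<-2r$. This forces $\alpha(\alpha-1)\cdots(\alpha-2r+1)=0$. Hence $Y=Y_++Y_-$, where $Y_+$ is a polynomial of degree $\alpha\in\{0,\dots,2r-1\}$ and $Y_-$ has only negative integer powers of $t$.

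For $j=18r$ we have $Y^{(j)}=Y_-^{(j)}$, which has degree $\deg Y_--18r$. So (14) gives
$$\deg(Y_-/Y_+)\le-17E+18r<-16E .$$

By (10) and the definitions of $\Lambda$ and $Y$, we have $F=Qq_0/(R_0\Gamma Y)$. Taking logarithmic derivatives,
$$\frac{F'}F=\left(\frac{Q'}Q+\frac{q_0'}{q_0}-\frac{R_0'}{R_0}-\chi-\frac{Y_+'}{Y_+}\right)+O(t^{-16E-2}).\tag{15}$$
The rational function in parentheses has a denominator $D\ne0$ with
$$\deg D\le E+3r+3E+3E+2r\le8E<n .$$

Let $\overline D$ be obtained by conjugating the coefficients of $D$. Multiply (15) by $D\overline D$ and take the coefficient of $t^{-1}$. The right side gives $0$. Since $F'/F=\sum_{\beta\in B}(t-\beta)^{-1}$ and $B\subset\mathbb R$, we obtain
$$\sum_{\beta\in B}|D(\beta)|^2=0 .$$
Thus $D$ has $n>\deg D$ distinct roots, a contradiction. This proves Lemma 6. $\blacksquare$

## 5. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Put
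$$\sigma=s/d,\qquad\varepsilon=10^{-29},\qquad r=\lfloor\varepsilon d\min(1,\sigma)^{30}\rfloor .$$
If $r=0$, the assertion is (1). So assume $r\ge1$; in particular $d\ge4$. Set
$$c=\lceil30\max(1,\sigma)\rceil,\qquad E=cr,\qquad k=26r .$$
Since $c\le31\max(1,\sigma)$, we have $8E\le248\,\varepsilon s\le s$.

Apply Proposition 5 to $B=S\cup\{0\}$, which has $s+1>8E$ elements. It gives a solution of (6) of weight at most $L=s+ck-E$. Put $s'=s-(E-k)$, so that $s/2\le s'<s$. Proposition 4 yields
$$|A|\le\sum_{i=0}^k\frac{h_{k-i}}{h_k}\,N(s'+ci).\tag{16}$$

By (5), for $1\le j\le k$,
$$\frac{h_{j-1}}{h_j}\le\frac j{j+d-3}\le\frac{2k}d .$$
Also $N(m+1)/N(m)=1+d/(m+1)$. This ratio is at most $1+2/\sigma$ for $m\ge s'$, and at least $1+1/\sigma$ for $m<s$.

The ratio of consecutive terms in (16) is therefore at most
$$\frac{2k}d\Big(1+\frac2\sigma\Big)^c\le52\,\varepsilon\,\min(1,\sigma)^{30}\Big(1+\frac2\sigma\Big)^c\le52\,\varepsilon\max(3^{30},e^{62})<\frac12 .$$
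Here $3^{30}$ covers the case $\sigma\le1$, and $e^{62}$ covers $\sigma>1$. Hence $|A|\le2N(s')$.

Finally, $s-s'=(c-26)r\ge4r\max(1,\sigma)$, and $(1+1/\sigma)^{\max(1,\sigma)}\ge2$. Therefore
$$|A|\le2\Big(1+\frac1\sigma\Big)^{-(s-s')}N(s)\le2\cdot16^{-r}N(s)\le8^{-r}\binom{d+s}s.\qquad\blacksquare$$

*Proof of Corollary 3.* Suppose that $s/\sqrt d\to\infty$. Along those $d$ with $s\le d^{30/31}$, the factor in (2) tends to $0$. Along the remaining $d$ we have $d\min(1,s/d)^{30}\ge d^{1/31}$, so the factor in Theorem 2 tends to $0$.

Conversely, suppose that $s\le C\sqrt d$ along a subsequence. For large $d$ in that subsequence,
$$\frac{g(d,s)}{\binom{d+s}s}\ge\frac{\binom{d+1}s}{\binom{d+s}s}=\prod_{i=0}^{s-1}\Big(1-\frac{s-1}{d+s-i}\Big)\ge\Big(1-\frac sd\Big)^s\ge e^{-2C^2}.\qquad\blacksquare$$
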